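\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}
\newcommand{\conc}{{}^{\frown}}

\begin{document}

\begin{abstract}
We prove in ZFC that $\omega_1^2\not\to(\omega_1^2,3)^2$, which answers a question of Erd\H{o}s and Hajnal. In fact, the \emph{ordinal Ramsey number} $R(\lambda^2,3)$ is $\lambda^3$ for every infinite successor cardinal $\lambda$.
\end{abstract}

\title{Determining the ordinal Ramsey number $R(\omega_1^2,3)$ in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}
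\maketitle

\section{Introduction}

Let $\otp(X)$ stand for the order type of a well-ordered set $X$. Expressions such as $\lambda^2$ and $\kappa\cdot\omega$ refer to ordinal arithmetic. Given ordinals $\alpha,\beta$ and a natural number $k$, the relation
\[
\beta\to(\alpha,k)^2
\]
asserts that every graph with vertex set $\beta$ has an independent set of order type $\alpha$ or a clique of size $k$. The least such $\beta$ is the \emph{ordinal Ramsey number} $R(\alpha,k)$. Background on these relations can be found in \cite{HajLar}.

Specker \cite{Specker} proved that $\omega^2\to(\omega^2,k)^2$ for all finite $k$, whereas $\omega^3\not\to(\omega^3,3)^2$. Hajnal \cite{Hajnal} showed that under the continuum hypothesis the first of these results does not lift to $\omega_1$, that is, $\omega_1^2\not\to(\omega_1^2,3)^2$. Erd\H{o}s and Hajnal asked whether the positive relation follows from $\mathrm{MA}_{\aleph_1}+2^{\aleph_0}=\aleph_2$; see \cite{EH71,EH74,Komjath}. Baumgartner \cite{Baum89} proved that $\mathrm{MA}_{\aleph_1}$ does imply $\omega_1\cdot\omega\to(\omega_1\cdot\omega,3)^2$, and he asked whether the Proper Forcing Axiom implies $\omega_1^2\to(\omega_1^2,3)^2$. For a recent account of both questions see \cite{Golshani}.

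The negative relation has so far been obtained only under additional hypotheses. Baumgartner \cite{Baum75} derived it from a Suslin tree, and Larson \cite{Larson} from $\mathfrak d=\aleph_1$. Golshani \cite{Golshani} recently showed that it is consistent with $2^{\aleph_0}=\aleph_2$ and Martin's Axiom for $\sigma$-centered posets. For an arbitrary infinite successor cardinal $\lambda$, the relation $\lambda^2\not\to(\lambda^2,3)^2$ was known under GCH \cite{Hajnal,Baum75}.

Here we prove, in ZFC alone, that for every infinite successor cardinal $\lambda$,
\[
\lambda^2\not\to(\lambda^2,3)^2,\qquad\text{and moreover}\qquad R(\lambda^2,3)=\lambda^3 .
\]
The case $\lambda=\omega_1$ answers both questions negatively. We also deduce that $\mu^2\not\to(\mu^2,3)^2$ for every infinite cardinal $\mu$ whose cofinality is a successor cardinal.

\subsection{Description of proof}
Our proof bears some resemblance to the method by which Mermelstein \cite{Mer} computed the closed Ramsey number $R^{cl}(\omega\cdot2,3)$. He views an ordinal as a tree and thins it out to a \emph{skeleton}, a fully branching subtree, on which a given colouring is governed by a small amount of data. His lower bound comes from a graph defined by inequalities between coordinates, in which a triangle would yield an impossible chain of inequalities. We use none of the results of \cite{Mer}.

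Let $\lambda=\kappa^+$. The tree underlying $\lambda^2$ has only two levels, so we first create more. We embed each ordinal $\xi<\lambda$ into a fixed linear order $L$ of size $\kappa$. An interval of $L$ and a point inside it then mark three ordinals below $\xi$, which serve as extra coordinates of $\xi$. We canonize the would-be independent set, where \cite{Mer} canonizes the colouring. In any subset of $\lambda^2$ of full order type, one choice of the interval and the point produces a skeleton with four levels in each of $\lambda$ many columns (Proposition \ref{canonical}). Two such skeletons can be interleaved at will, as in Specker's proof of $\omega^3\not\to(\omega^3,3)^2$.

The right interval depends on the set, so the graph has to provide edges for all intervals at once. The main point is that this can be done without creating triangles. It rests on the following fact about linear orders.

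\begin{lemma}
\label{convexLemma}
Let $D,D'$ be convex subsets of a linear order which are either disjoint or comparable under inclusion. Suppose that
\[
p_1<p_2<p_3<p_4,\qquad q_1<q_2,\qquad p_1,q_2\in D,\qquad q_1,p_4\in D'.
\]
Then $p_2,q_1\in D$ or $p_3,q_2\in D'$.
\end{lemma}

\begin{proof}
Of two disjoint convex sets, one lies entirely below the other. Since $p_1<p_4$ and $q_1<q_2$, neither of $D,D'$ lies below the other, so one contains the other. If $D'\subseteq D$, then $p_1,p_4,q_1\in D$, and $p_2\in D$ by convexity. If $D\subseteq D'$, then $p_1,p_4,q_2\in D'$, and $p_3\in D'$ by convexity.
\end{proof}

The upper bound $R(\lambda^2,3)\leq\lambda^3$ is a routine recursion, for which we claim no novelty.

\section{Preliminaries}

For the rest of the paper, \textbf{$\kappa$ is an infinite cardinal and $\lambda=\kappa^+$}. We identify $\lambda^2$ with $\lambda\times\lambda$ under the lexicographic order.

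\begin{notation}
Let $W\subseteq\lambda\times\lambda$.
\begin{itemize}
\item For $\alpha<\lambda$, the \emph{column} of $W$ at $\alpha$ is $W_\alpha=\{\xi<\lambda : (\alpha,\xi)\in W\}$.
\item $W$ is \emph{large} if $W_\alpha$ is unbounded in $\lambda$ for unboundedly many $\alpha<\lambda$.
\end{itemize}
For finite sequences $s,t$, we write $s\sqsubseteq t$ if $s$ is an initial segment of $t$, possibly equal to $t$. We write $s\conc i$ for the result of appending $i$ to $s$.
\end{notation}

The next lemma is well known.

\begin{lemma}
\label{largeLemma}
\leavevmode
\begin{enumerate}
\item A set $W\subseteq\lambda\times\lambda$ has order type $\lambda^2$ if and only if it is large.
\item A set of order type $\lambda^2$ is not the union of at most $\kappa$ subsets of smaller order type.
\end{enumerate}
\end{lemma}

\begin{proof}
A large set clearly has order type $\lambda^2$. If $W$ is not large, fix $\delta<\lambda$ with $|W_\alpha|\leq\kappa$ for all $\alpha\geq\delta$. Every proper initial segment of $W\setminus(\delta\times\lambda)$ has size at most $\kappa$, so $\otp(W)\leq\lambda\cdot\delta+\lambda<\lambda^2$. This proves (1). Since $\lambda$ is regular, a union of at most $\kappa$ sets that are not large is not large, and (2) follows.
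\end{proof}

\subsection{Skeletons}

We regard the elements of $[\lambda]^n$ as strictly increasing sequences of length $n$. The following is our counterpart of the skeletons of \cite{Mer}.

\begin{definition}
A nonempty set $S\subseteq[\lambda]^n$ is a \emph{skeleton} if, whenever $t$ is a proper initial segment of a member of $S$, there are unboundedly many $\theta<\lambda$ such that $t\conc\theta$ is an initial segment of a member of $S$.
\end{definition}

Thus a member of a skeleton can be chosen one coordinate at a time, with each coordinate as high as we please. There is a standard test for containing a skeleton.

\begin{definition}
A set $C\subseteq\lambda$ \emph{separates} $(\theta_1,\dots,\theta_n)\in[\lambda]^n$ if there are $\delta_1,\dots,\delta_n\in C$ with
\[
\delta_1\leq\theta_1<\delta_2\leq\theta_2<\dots<\delta_n\leq\theta_n .
\]
\end{definition}

\begin{lemma}
\label{clubLemma}
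If $Q\subseteq[\lambda]^n$ contains no skeleton, then some club $C\subseteq\lambda$ separates no member of $Q$.
\end{lemma}

\begin{proof}
Call $t\in[\lambda]^n$ \emph{good} if $t\in Q$. By downward recursion on $k<n$, call $t\in[\lambda]^k$ good if $t\conc\theta$ is good for unboundedly many $\theta<\lambda$. Call the remaining increasing sequences of length at most $n$ \emph{bad}.

If the empty sequence were good, the members of $Q$ all of whose initial segments are good would form a skeleton. So the empty sequence is bad.

For each bad $t$ of length less than $n$, fix $g(t)<\lambda$ above all entries of $t$ such that $t\conc\theta$ is bad for every $\theta\geq g(t)$. Let $C$ be the club of all $\delta<\lambda$ such that $g(t)<\delta$ for every such $t$ with entries below $\delta$.

Suppose that $\delta_1,\dots,\delta_n$ witness that $C$ separates $(\theta_1,\dots,\theta_n)$. If $k<n$ and $t=(\theta_1,\dots,\theta_k)$ is bad, then $g(t)<\delta_{k+1}\leq\theta_{k+1}$, so $t\conc\theta_{k+1}$ is bad too. By induction $(\theta_1,\dots,\theta_n)$ is bad, so it is not in $Q$.
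\end{proof}

\subsection{The intervals $J(\xi,s)$}

Let $L$ be the set of all finite sequences of ordinals below $\kappa$, so that $|L|=\kappa$. Order $L$ lexicographically: $s<t$ if $s$ is a proper initial segment of $t$, or if $s$ has the smaller entry at the first place where the two have different entries. For $s\in L$ put
\[
D_s=\{t\in L : s\sqsubseteq t\}.
\]

\begin{observation}
\label{cones}
Each $D_s$ is convex, because a sequence outside $D_s$ compares in the same way with all members of $D_s$. Any two sets of this form are disjoint or comparable under inclusion.
\end{observation}

The following fact is classical. It is close to the Milner--Rado paradox \cite{MilRad}, and Todorcevic's function $\rho_0$ \cite{Tod} gives explicit maps of this kind for a variant of the order. We need no coherence between the maps.

\begin{lemma}
\label{embedding}
For every $\xi<\lambda$ there is a strictly increasing map $f_\xi:\xi\to L$.
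\end{lemma}

\begin{proof}
We use induction on $\xi$, the cases $\xi\leq1$ being trivial. An ordinal $\xi$ with $1<\xi<\lambda$ splits into consecutive intervals $I_i$ $(i<\nu)$, where $\nu\leq\kappa$ and each $I_i$ has order type less than $\xi$. Indeed, if $\xi$ is a successor we split off its last point. If $\xi$ is a limit we cut it along a continuous cofinal sequence of length $\cf(\xi)\leq\kappa$. By induction there are strictly increasing maps $g_i:I_i\to L$. For $\theta\in I_i$, let $f_\xi(\theta)$ be the sequence consisting of $i$ followed by $g_i(\theta)$.
\end{proof}

\begin{notation}
Fix such maps $f_\xi$ once and for all. For $\xi<\lambda$ and $s\in L$ put
\[
J(\xi,s)=\{\theta<\xi : f_\xi(\theta)\in D_s\}.
\]
By Observation \ref{cones}, this is an interval of ordinals, possibly empty.
\end{notation}

\begin{lemma}
\label{intervalLemma}
Let $\delta<\delta'<\xi<\lambda$, and let $H$ be a subset of the open interval $(\delta,\delta')$ with $\otp(H)=\kappa\cdot\omega$. Then there is $s\in L$ such that $J(\xi,s)\subseteq(\delta,\delta')$ and $J(\xi,s)\cap H$ is infinite.
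\end{lemma}

\begin{proof}
Let
\[
P=\{p\in L : p\sqsubseteq f_\xi(\delta)\text{ or }p\sqsubseteq f_\xi(\delta')\}.
\]
This set is finite and contains the empty sequence. Since $f_\xi$ is injective, all but finitely many $\theta\in H$ satisfy $f_\xi(\theta)\notin P$. For these $\theta$, write the shortest initial segment of $f_\xi(\theta)$ outside $P$ as $p(\theta)\conc i(\theta)$, where $p(\theta)\in P$ and $i(\theta)<\kappa$. For $p\in P$, let $H_p$ be the set of those $\theta$ with $p(\theta)=p$.

The ordinal $\kappa\cdot\omega$ is a power of $\omega$, so it is not a finite union of sets of smaller order type. Hence $\otp(H_p)=\kappa\cdot\omega$ for some $p\in P$. As $f_\xi$ is increasing, the map $\theta\mapsto i(\theta)$ is nondecreasing on $H_p$. If all its fibres in $H_p$ were finite, every element of $H_p$ would have fewer than $\kappa$ predecessors in $H_p$, and so $\otp(H_p)\leq\kappa$. Therefore it takes some value $i$ infinitely often on $H_p$.

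Let $s=p\conc i$. Then $J(\xi,s)\cap H$ is infinite. Since $s\notin P$, the interval $J(\xi,s)$ contains neither $\delta$ nor $\delta'$. It meets $(\delta,\delta')$, so it is contained in $(\delta,\delta')$.
\end{proof}

\section{Reducing a large set to a canonical set}

\begin{definition}
For $X\subseteq\lambda$ and $s,w\in L$, let
\[
Q(X,s,w)=\{(a,m,b,\xi)\in[\lambda]^4 : \xi\in X,\ J(\xi,s)=[a,b),\ f_\xi(m)=w\}.
\]
The pair $(s,w)$ is a \emph{label} of $X$ if $Q(X,s,w)$ contains a skeleton.
\end{definition}

The ordinals $a,m,b$ are the extra coordinates of $\xi$ mentioned in the introduction.

\begin{lemma}
\label{labelLemma}
Every unbounded $X\subseteq\lambda$ has a label.
\end{lemma}

\begin{proof}
Suppose not. Apply Lemma \ref{clubLemma} to $Q(X,s,w)$ for each of the $\kappa$ pairs $(s,w)$, and intersect the resulting clubs. This gives a club $C\subseteq\lambda$ which separates no member of any $Q(X,s,w)$.

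Pick $\delta\in C$ and let $H$ consist of the next $\kappa\cdot\omega$ elements of $C$. Pick $\delta'<\delta''$ in $C$ above all elements of $H$, and pick $\xi\in X$ with $\xi\geq\delta''$. Let $s$ be given by Lemma \ref{intervalLemma}, and write $J(\xi,s)=[a,b)$. Then $\delta<a$ and $b\leq\delta'$.

Choose $h_0<h_1<h_2$ in $J(\xi,s)\cap H$, and set $m=h_1$ and $w=f_\xi(m)$. We have
\[
\delta<a<h_1=m<h_2<b<\delta''\leq\xi .
\]
So $(a,m,b,\xi)\in Q(X,s,w)$, and the points $\delta,h_1,h_2,\delta''$ show that $C$ separates this tuple. This contradicts the choice of $C$.
\end{proof}

\begin{definition}
A large set $W\subseteq\lambda\times\lambda$ is \emph{canonical} if its nonempty columns have a common label.
\end{definition}

\begin{prop}
\label{canonical}
Every subset of $\lambda\times\lambda$ of order type $\lambda^2$ has a canonical subset.
\end{prop}

\begin{proof}
By Lemma \ref{largeLemma} the set has $\lambda$ many unbounded columns, and by Lemma \ref{labelLemma} each of them has a label. There are only $\kappa$ possible labels, so $\lambda$ many of these columns share one. Discard all other columns.
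\end{proof}

So in order to show that a graph on $\lambda\times\lambda$ has no independent set of order type $\lambda^2$, it is enough to find an edge in every canonical set.

\section{Triangle-free graphs}

We record two standard ways of carrying a triangle-free graph from $\lambda^2$ to other ordinals. The second is Specker's pinning argument \cite{Specker}.

\begin{lemma}
\label{sumLemma}
If $\lambda^2\not\to(\lambda^2,3)^2$, then $\theta\not\to(\lambda^2,3)^2$ for every $\theta<\lambda^3$.
\end{lemma}

\begin{proof}
It suffices to treat $\theta=\lambda^2\cdot\delta$ with $\delta<\lambda$. Split $\theta$ into $\delta$ consecutive intervals of order type $\lambda^2$. On each interval put a graph witnessing the hypothesis, and add no other edges. The result is triangle-free. An independent set of order type $\lambda^2$ would, by Lemma \ref{largeLemma}(2), meet one of the intervals in a set of order type $\lambda^2$, which is impossible.
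\end{proof}

\begin{lemma}
\label{pinningLemma}
Let $\theta$ be an ordinal, and let $\pi:\theta\to\lambda\times\lambda$ be such that $\pi[Y]$ is large for every $Y\subseteq\theta$ of order type $\theta$. If $\lambda^2\not\to(\lambda^2,3)^2$, then $\theta\not\to(\theta,3)^2$.
\end{lemma}

\begin{proof}
Take a graph on $\lambda\times\lambda$ witnessing the hypothesis. Join $u,v<\theta$ exactly when $\pi(u)$ and $\pi(v)$ are adjacent. Then $\pi$ maps triangles to triangles and independent sets to independent sets.
\end{proof}

\section{Proof of the theorem}

\begin{prop}
\label{upperBound}
$\lambda^3\to(\lambda^2,3)^2$.
\end{prop}

\begin{proof}
Consider a triangle-free graph on $\lambda^3$. The neighbourhood $N(v)$ of any vertex $v$ is independent, so we may assume that $\otp(N(v))<\lambda^2$ for all $v$. Split $\lambda^3$ into consecutive intervals $B_\alpha$ $(\alpha<\lambda)$ of order type $\lambda^2$, and fix $h:\lambda\to\lambda$ taking every value $\lambda$ times. By recursion on $i<\lambda$ choose
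\[
v_i\in B_{h(i)}\setminus\Bigl(\{v_j:j<i\}\cup\bigcup_{j<i}N(v_j)\Bigr).
\]
This is possible by Lemma \ref{largeLemma}(2). The set $\{v_i:i<\lambda\}$ is independent and has $\lambda$ points in each $B_\alpha$, so its order type is at least $\lambda^2$.
\end{proof}

\begin{prop}
\label{lowerBound}
$\lambda^2\not\to(\lambda^2,3)^2$.
\end{prop}

\begin{proof}
Define a graph $G$ on $\lambda\times\lambda$ as follows. Vertices with the same first coordinate are not adjacent. For $\alpha<\beta$, the vertices $(\alpha,\xi)$ and $(\beta,\eta)$ are adjacent if and only if all of the following hold:
\begin{enumerate}[(E1)]
\item $\beta<\xi<\eta$;
\item $f_\xi(\beta)<f_\eta(\xi)$;
\item there is $s\in L$ such that
\[
\beta\in J(\xi,s),\qquad \xi\in J(\eta,s),\qquad J(\xi,s)\cap J(\eta,s)=\emptyset .
\]
\end{enumerate}

\medskip
\noindent\textbf{Claim 1.} $G$ contains no triangle.

\begin{proof}
Suppose that $x=(\alpha,\xi)$, $y=(\beta,\eta)$ and $z=(\gamma,\zeta)$ form a triangle, with $\alpha<\beta<\gamma$. By (E1),
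\[
\alpha<\beta<\gamma<\xi<\eta<\zeta .
\]
Let $s$ witness (E3) for the edge $xy$, and let $t$ witness (E3) for the edge $yz$. Then
\[
f_\xi(\beta),\ f_\eta(\xi)\in D_s
\qquad\text{and}\qquad
f_\eta(\gamma),\ f_\zeta(\eta)\in D_t .
\]
Condition (E2) for the edge $xz$ says that $f_\xi(\gamma)<f_\zeta(\xi)$. Since $f_\xi$, $f_\eta$ and $f_\zeta$ are strictly increasing, we obtain
\[
f_\xi(\beta)<f_\xi(\gamma)<f_\zeta(\xi)<f_\zeta(\eta)
\qquad\text{and}\qquad
f_\eta(\gamma)<f_\eta(\xi).
\]
By Observation \ref{cones}, Lemma \ref{convexLemma} applies to these two chains, with $D=D_s$ and $D'=D_t$. It leaves two possibilities.
\begin{itemize}
\item $f_\xi(\gamma),f_\eta(\gamma)\in D_s$. Then $\gamma\in J(\xi,s)\cap J(\eta,s)$, contrary to the choice of $s$.
\item $f_\zeta(\xi),f_\eta(\xi)\in D_t$. Then $\xi\in J(\eta,t)\cap J(\zeta,t)$, contrary to the choice of $t$.
\end{itemize}
So there is no such triangle.
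\end{proof}

\medskip
\noindent\textbf{Claim 2.} Every $W\subseteq\lambda\times\lambda$ of order type $\lambda^2$ contains an edge of $G$.

\begin{proof}
By Proposition \ref{canonical} we may assume that $W$ is canonical. Let $(s,w)$ be a common label of its nonempty columns, and let $A=\{\alpha:W_\alpha\neq\emptyset\}$, an unbounded subset of $\lambda$. For each $\alpha\in A$ fix a skeleton $S_\alpha\subseteq Q(W_\alpha,s,w)$.

Fix any $\alpha\in A$. We choose $\beta\in A$ and tuples $(a,m,b,\xi)\in S_\alpha$ and $(a',m',b',\eta)\in S_\beta$, in the following order:
\begin{enumerate}
\item the first coordinate $a$ of some member of $S_\alpha$;
\item $\beta\in A$ above both $\alpha$ and $a$;
\item $m,b$ above $\beta$ such that $(a,m,b)$ extends to a member of $S_\alpha$;
\item $a',m'$ above $b$ such that $(a',m')$ extends to a member of $S_\beta$;
\item $\xi$ above $m'$ such that $(a,m,b,\xi)\in S_\alpha$;
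\item $b',\eta$ above $\xi$ such that $(a',m',b',\eta)\in S_\beta$.
\end{enumerate}
These choices are possible because $A$ is unbounded and $S_\alpha,S_\beta$ are skeletons. The outcome is drawn in Appendix \ref{figure}. The vertices $(\alpha,\xi)$ and $(\beta,\eta)$ lie in $W$, we have $\alpha<\beta$, and
\[
a<\beta<m<b<a'<m'<\xi<b'<\eta .
\]
In particular (E1) holds. Condition (E2) holds because
\[
f_\xi(\beta)<f_\xi(m)=w=f_\eta(m')<f_\eta(\xi).
\]
Finally, $J(\xi,s)=[a,b)$ contains $\beta$, $J(\eta,s)=[a',b')$ contains $\xi$, and these two intervals are disjoint. This is (E3), so the two vertices are adjacent.
\end{proof}

The two claims show that $G$ witnesses $\lambda^2\not\to(\lambda^2,3)^2$.
\end{proof}

Combining the two propositions with Lemma \ref{sumLemma}, we obtain the theorem.

\begin{corollary}
$R(\lambda^2,3)=\lambda^3$ for every infinite successor cardinal $\lambda$. In particular, $\omega_1^2\not\to(\omega_1^2,3)^2$ and $R(\omega_1^2,3)=\omega_1^3$. \qed
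\end{corollary}

Pinning spreads the negative relation further. The reduction from a singular cardinal to its cofinality in item (1) below is not new; compare \cite{Baum75}.

\begin{corollary}
Let $\lambda$ be an infinite successor cardinal.
\begin{enumerate}
\item If $\mu$ is a cardinal of cofinality $\lambda$, then $\mu^2\not\to(\mu^2,3)^2$.
\item If $\theta$ is an ordinal of cofinality $\lambda$ with $\lambda<\theta<\lambda^+$, then $\theta\not\to(\theta,3)^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $\langle\mu_i:i<\lambda\rangle$ be increasing and cofinal in $\mu$. For $\alpha<\mu$, let $g(\alpha)$ be the least $i$ with $\alpha<\mu_i$. Identify $\mu^2$ with $\mu\times\mu$ and put $\pi(\alpha,\xi)=(g(\alpha),g(\xi))$.

Suppose that $Y\subseteq\mu\times\mu$ and $\pi[Y]$ is not large. Then there is $\delta<\lambda$ such that the set $Y^i=\{(\alpha,\xi)\in Y:g(\alpha)=i\}$ has size less than $\mu$ whenever $\delta\leq i<\lambda$. Since $\cf(\mu)=\lambda$, every proper initial segment of $\bigcup_{i\geq\delta}Y^i$ has size less than $\mu$. Hence $\otp(Y)\leq\mu\cdot\mu_\delta+\mu<\mu^2$, and Lemma \ref{pinningLemma} applies.

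(2) If $\theta=\theta_0+\theta_1$ with $\theta_0,\theta_1<\theta$, use the complete bipartite graph between the two summands. Otherwise, split $\theta$ into consecutive bounded intervals $I_i$ $(i<\lambda)$, and let $\pi$ map each $I_i$ injectively into $\{i\}\times\lambda$. If $Y\subseteq\theta$ and $\pi[Y]$ is not large, then $|Y\cap I_i|<\lambda$ for all sufficiently large $i$. So $\otp(Y)\leq\theta'+\lambda<\theta$ for some $\theta'<\theta$, and Lemma \ref{pinningLemma} applies again.
\end{proof}

\begin{remark}
Consequently, an infinite cardinal $\mu$ with $\mu^2\to(\mu^2,3)^2$ has countable or weakly inaccessible cofinality. Our method does not address those cardinals, since it needs one linear order of size less than $\lambda$ that embeds all ordinals below $\lambda$.
\end{remark}

\appendix

\section{Visualization of Proposition \ref{lowerBound}}
\label{figure}

The picture shows the edge found in Claim 2. The two lines are the domains of $f_\xi$ and $f_\eta$. The thick segments are mapped into $D_s$, and the two hollow points are both mapped to $w$.

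\begin{center}
\begin{tikzpicture}[x=1cm,y=1cm]
\draw (0,1.5) -- (7.5,1.5);
\draw (0,0) -- (10,0);
\node[left] at (0,1.5) {$f_\xi$};
\node[left] at (0,0) {$f_\eta$};
\draw[line width=2.5pt] (1,1.5) -- (4,1.5);
\draw[line width=2.5pt] (5.5,0) -- (8.5,0);
\draw[dashed] (2,0) -- (2,1.5);
\draw[dashed] (7.5,0) -- (7.5,1.5);
\draw[fill=white] (3,1.5) circle (3pt);
\draw[fill=white] (6.5,0) circle (3pt);
\fill (2,0) circle (2pt);
\fill (7.5,1.5) circle (2pt);
\fill (10,0) circle (2pt);
\node[above] at (1,1.6) {$a$};
\node[above] at (3,1.6) {$m$};
\node[above] at (4,1.6) {$b$};
\node[above] at (7.5,1.6) {$\xi$};
\node[below] at (2,-0.1) {$\beta$};
\node[below] at (5.5,-0.1) {$a'$};
\node[below] at (6.5,-0.1) {$m'$};
\node[below] at (8.5,-0.1) {$b'$};
\node[below] at (10,-0.1) {$\eta$};
\end{tikzpicture}
\end{center}

\end{document}
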